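# Depth, wild inertia and finiteness in the Fargues–Scholze correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a nonarchimedean local field $E$ of residue characteristic $p$, and let $\pi\mapsto\varphi_\pi$ be the Fargues–Scholze correspondence. For $p$-adic $E$ we prove that the depths of $\pi$ and $\varphi_\pi$ differ by a bounded amount, and that the correspondence has finite fibres. There is no hypothesis on $G$ or $p$. For tamely ramified $G$, over any $E$, we prove that $\operatorname{depth}\varphi_\pi\le\operatorname{depth}\pi$, and we compute the leading term of $\varphi_\pi$ on wild inertia from a minimal $K$-type of $\pi$. We apply this to epipelagic representations and to Yun's generalized Kloosterman sheaves.

## 1. Introduction

Yun [Y] attached local systems on $\mathbb G_m$ to the epipelagic representations of Reeder and Yu. Their wild monodromy was left as a prediction [RY, §7.1], and their rigidity was conditional on it. Behind that prediction lies a general question. How does the restriction of a representation to small compact subgroups determine the restriction of its Langlands parameter to the higher ramification groups? We answer this to leading order, in every residue characteristic.

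### Notation

Let $E$ have uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $C$ be a completed algebraic closure, with residue field $k$ and valuation $v(\varpi)=1$. For $r\in\mathbb Q$ let $k(r)$ be the $k$-line $\{v\ge r\}/\{v>r\}$. Let $I\supset I^r\supset I^{r+}$ be the inertia group with its upper numbering filtration.

Let $\mathfrak g=\operatorname{Lie}G$. Let $\hat T\subset\hat G$ be the dual torus and dual group, $W$ the Weyl group, and $\mathbb X=X^*(\hat T)$.

The letter $\pi$ denotes an irreducible smooth representation of $G(E)$ over $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$, with $\ell\ne p$, and $\varphi_\pi$ is its semisimple parameter [FS]. The depth of $\pi$ is that of Moy and Prasad [MP]. The depth of $\varphi$ is the infimum of the $r\ge0$ for which $\varphi$ is trivial in $H^1(I^{r+},\hat G)$.

Fix a nontrivial character $\psi$ of $\mathbb F_p$, and a character $\psi_E$ of $E$ that is trivial on $\varpi O_E$ and induces $\psi\circ\mathrm{tr}$ on $\mathbb F_q$.

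### Results

**Theorem A.** *Let $G$ be any connected reductive group over $E$. There is a constant $c$ such that $\operatorname{depth}\varphi_\pi\le\operatorname{depth}\pi+c$ for all $\pi$. Suppose that the characteristic of $E$ is zero, or is very good for $G$. Then $c$ can be chosen so that*
$$|\operatorname{depth}\varphi_\pi-\operatorname{depth}\pi|\le c\quad\text{for all }\pi,$$
*and over $\overline{\mathbb Q}_\ell$ the map $\pi\mapsto\varphi_\pi$ has finite fibres.*

For tame groups there is an exact formula. Over an algebraically closed field, every $X\in\mathfrak g^*$ vanishes on $\mathfrak n=\operatorname{Lie}U$ for some Borel subgroup $B$ with unipotent radical $U$. Indeed, $X$ gives a section of the bundle $\mathfrak n^*$ on the flag variety, whose top Chern class has degree $|W|$. Then $X$ induces a linear form on $\operatorname{Lie}(B/U)$, that is, a homomorphism $\theta$ from $\mathbb X$ to the ground field. We call $\theta$ a *system of eigenvalues* of $X$.

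On the Galois side, a character $\eta:I^r/I^{r+}\to\mu_p$ is determined by its refined Swan conductor $\mathrm{rsw}(\eta)\in k(-r)$, recalled in §2.2.

**Theorem B.** *Suppose that $G$ splits over a tame extension. Let $x$ be a rational point of the building, let $r\in\mathbb Q_{>0}$, and let $X\in\mathfrak g^*(E)_{x,-r}$ have a system of eigenvalues $\theta:\mathbb X\to C$. Suppose that $\pi$ contains the character $\psi_E\circ X$ of $G(E)_{x,r}/G(E)_{x,r+}\cong\mathfrak g(E)_{x,r}/\mathfrak g(E)_{x,r+}$. Then $\varphi_\pi$ is trivial on $I^{r+}$. After conjugation it maps $I^r$ into $\hat T[p]$, and*
$$\mathrm{rsw}(\nu\circ\varphi_\pi|_{I^r})=\theta(\nu)\quad\text{in }k(-r),\qquad\text{for all }\nu\in\mathbb X .$$

The prime $p$ is arbitrary here, and it may divide the denominator of $r$.

**Theorem C.** *If $G$ splits over a tame extension, then $\operatorname{depth}\varphi_\pi\le\operatorname{depth}\pi$ for all $\pi$. Equality holds if $\operatorname{depth}\pi\in\mathbb Z_{(p)}$. It holds for all $\pi$ if $p$ is very good for $G$.*

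The inequality can be strict, for instance for $\mathrm{SL}_2$ with $p=2$ [AMPS]. Theorem B says exactly when this happens: the leading terms of all eigenvalues of the minimal $K$-type vanish.

In §9 we deduce the Reeder–Yu prediction in depth $1/m$ when $p\nmid m$ and $p$ is not a torsion prime for $\hat G$. We also deduce the rigidity and the Euler characteristics of Yun's sheaves in that case.

### Previous results

The best general result is due to Cotner and Feng [CF]. They compute inertial parameters of Yu's supercuspidal representations, and deduce depth preservation and finiteness of fibres when $G$ is tame and $p\nmid|W|$. Under that hypothesis Yu's construction is exhaustive. Their information on inertia is finer than ours, but our argument needs no construction of supercuspidal representations.

Comparisons with the classical correspondence are known for inner forms of $\mathrm{GL}_n$ and for various classical groups [FS, HKW, DHKZ]. In equal characteristic, Genestier and Lafforgue [GL] bound ramification in terms of the principal congruence level, and Gan, Harris and Sawin [GHS] prove that certain parameters are wildly ramified.

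Chen, DeBacker and Tsai [CDT] conjectured that the semisimple part of a minimal $K$-type gives the restriction of the parameter to $I^r$. Theorem B proves this in positive depth for the Fargues–Scholze correspondence. We label characters of $I^r/I^{r+}$ by refined Swan conductors, and we do not compare this labelling with theirs.

Xu and Yi [XY] proved the Reeder–Yu prediction and rigidity for Yun's sheaves attached to inner gradings with Kac coordinate $s_0=1$ and $p\nmid m$. The Iwahori case is in [HNY].

Two cases are not settled here: finiteness of fibres in positive characteristic that is not very good, and the Reeder–Yu formula for the Swan conductor when $p$ divides $m$ or is a torsion prime.

### Method

We move the legs of a Hecke operator in a disc of radius $|\varpi|^{1+r}$ on the Fargues–Fontaine curve. As in Abbes–Saito theory [AS], this disc sees exactly $I^r$.

The disc reduces to $\mathbb A^1_k$, even when $E$ is $p$-adic. Modifications close to the trivial one reduce to rational maps $g:\mathbb P^1_k\dashrightarrow G$ with $g(\infty)=1$, and the $K$-type becomes the Artin–Schreier sheaf of $X(\operatorname{res}g)$. This is a local version of the geometry in [HNY] and [Y, §3]. Torus localization then computes the excursion operators. The reduction maps are in the spirit of Gleason's specialization maps [Gl].

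**Signs.** The direction of Hecke modifications and of monodromy actions is a matter of convention, and changing it can only replace $\theta$ by $-\theta$. We write $\pm$ for signs that depend only on such conventions, and not on $E$, $G$, $r$ or $X$. The overall sign is absorbed into the definition of $\mathrm{rsw}$, so it is fixed by the case $G=\mathbb G_m$.

## 2. Discs and ramification

### 2.1. Reduction maps

Put $F=C^\flat$. Choose compatible powers $\varpi^t\in C$ for $t\in\mathbb Q$, and let $y^t\in F$ be the corresponding elements, so that $(y^t)^\sharp=\varpi^t$. All v-sheaves are over $k$.

A *test object* is a strictly totally disconnected space $S=\operatorname{Spa}(R,R^+)$ over $(F,O_F)$. Test objects form a basis of the v-topology. Put
$$\bar R=R^+/R^{\circ\circ},\qquad A_S=W_{O_E}(R^+).$$
For an untilt $R^\sharp$ we have $R^{\sharp+}/R^{\sharp\circ\circ}=\bar R$. Étale covers of the spectra of $\bar R$, $A_S$, $R^{\sharp+}$ and $R^\sharp$ split.

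A *reduction map* from a spatial diamond $\mathcal Z$ over $F$ to a $k$-variety $Z$ is a family of maps $\mathcal Z(S)\to Z(\bar R)$, natural in $S$. For a separated étale $U\to Z$ of finite type, define its *tube* by
$$U^{\rm an}(S)=\mathcal Z(S)\times_{Z(\bar R)}U(\bar R).$$
Over a test object, the tube is the generic fibre of the étale formal $R^+$-scheme lifting $U_{\bar R}$. By v-descent [Sc, Proposition 9.7], $U^{\rm an}\to\mathcal Z$ is therefore quasicompact, separated and étale.

Tubes preserve covers and fibre products, so they define a morphism of étale topoi $\mathrm{sp}:\mathcal Z\to Z$. The functor $\mathrm{sp}^*$ commutes with extension by zero.

For example, the closed unit polydisc $\mathbb B^n$ over $F$ reduces to $\mathbb A^n_k$. The tube of a connected étale $U\to\mathbb A^n_k$ is connected, being the generic fibre of a connected smooth formal scheme.

### 2.2. Refined Swan conductors

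Fix $r\in\mathbb Q_{>0}$. Let $L/\breve E$ be finite Galois, with group $\Gamma$. Let $\varpi_L$ be a uniformizer with minimal polynomial $f$, and put $c_\sigma=\sigma\varpi_L/\varpi_L-1$. Define $l>0$ by
$$\sum_{\sigma\in\Gamma}\min(l,v(c_\sigma))=r.$$
Then $\Gamma^r=\{\sigma:v(c_\sigma)\ge l\}$ by [Se, IV §3]. Put
$$P(z)=\frac{f(\varpi_L(1+z))}{f(0)}=\prod_\sigma\frac{c_\sigma-z}{1+c_\sigma}.$$

If $\Gamma^{r+}=1$, then $P$ induces a separable additive isogeny $\bar P:k(l)\to k(r)$, whose kernel is $\Gamma^r$ via $\sigma\mapsto c_\sigma$. Its pushout along a character $\eta:\Gamma^r\to\mu_p\cong\mathbb F_p$ is the covering $t^p-t=ba$ of the line $k(r)\ni a$, for a unique $b\in k(-r)$. We set $\mathrm{rsw}(\eta)=\pm b$.

The next lemma shows that this is independent of $L$ and $\varpi_L$. In particular, $\mathrm{rsw}$ is $I$-equivariant.

Let $\mathcal D_r\subset\operatorname{Spd}\breve E\times\operatorname{Spd}F$ be the locus of untilts on which $(1-y^\sharp/\varpi)/(y^r)^\sharp$ lies in $R^{\sharp+}$. This function defines a reduction map to $\mathbb A^1_k$, which we identify with $k(r)$ using $\varpi^r$.

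**Lemma 2.1.** *Over $\mathcal D_r$, the $\Gamma$-torsor $\operatorname{Spd}L\to\operatorname{Spd}\breve E$ is induced from a $\Gamma^r$-torsor. If $\Gamma^{r+}=1$, the latter is the tube of $\bar P$.*

*Proof.* Choose $y_L\in F$ whose untilt in $C$ is $\varpi_L$. The elements $f([y_L])$ and $\varpi-[y]$ of $W_{O_E}(O_F)$ are primitive of degree one, and both vanish at $C$. Their ratio is thus a unit, and its image in $W_{O_E}(k)$ is $f(0)/\varpi$. Hence on any untilt over $L$, with $z=y_L^\sharp/\varpi_L-1$, we have
$$P(z)=(1-y^\sharp/\varpi)(1+\text{a topologically nilpotent element}).\tag{2.1}$$

At a geometric point, translate by $\Gamma$ so that $v(z)$ is as large as possible. Then $v(P(z))=\sum_\sigma\min(v(z),v(c_\sigma))$, which is at least $r$ exactly when $v(z)\ge l$. So the preimage of $\mathcal D_r$ is the union of the translates of $\mathcal D^L=\{v(z)\ge l\}$. The translate by $\sigma$ equals $\mathcal D^L$ if $\sigma\in\Gamma^r$, and is disjoint from it otherwise. This proves the first assertion.

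On $\mathcal D^L$ we have $y_L^\sharp/\varpi_L\equiv1$. Hence for $b\in L^\times$, the function $b/(y^{v(b)})^\sharp$ has constant reduction, equal to the residue of $b/\varpi^{v(b)}$ in $k$. If $\Gamma^{r+}=1$, then (2.1) shows that the reduction of $z/(y^l)^\sharp$ defines an equivariant map from $\mathcal D^L$ to the tube of $\bar P$. A map of torsors is an isomorphism. ∎

The diamond $\mathcal D_r$ is that of the affinoid $D_r=\{|\varpi-[y]|\le|[y^{1+r}]|\ne0\}$ in $\operatorname{Spa}W_{O_E}(O_F)$, and the two have the same finite étale covers. So the proof also gives the following.

**(2.2)** If $I^r$ acts trivially on $L$, there is an $\breve E$-algebra map $L\to\mathcal O(D_r)$ that gives the inclusion $L\subset C$ at the centre. Modulo topologically nilpotent elements, $b/[y^{v(b)}]$ is the constant residue of $b/\varpi^{v(b)}$.

Define the *leg map* $\mathbb B\to\mathcal D_r$ by sending $a\in R^+$ to the untilt cut out by
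$$\xi_a=\varpi-[y]-[y^{1+r}a].$$
It respects the reduction maps to $\mathbb A^1_k$, and it sends $0$ to $C$. For $s>r$, its restriction to $y^{s-r}\mathbb B$ is the leg map for $s$.

**Lemma 2.2.** *The image of $\pi_1(\mathbb B,0)\to I$ under the leg map is $I^r$.*

*Proof.* Let $H_r$ be the image in a finite quotient $\Gamma$. Lemma 2.1 gives $H_r\subset\Gamma^r$. Applied to $\Gamma/\Gamma^{r+}$, it gives $H_r\Gamma^{r+}=\Gamma^r$, because the tube of $\bar P$ over $\mathbb B$ is connected. If $\Gamma^{r+}\ne1$, let $s$ be the first break greater than $r$. By descending induction on the breaks, $H_r\supset H_s=\Gamma^s=\Gamma^{r+}$. ∎

## 3. The main theorem

Theorems A and B will both follow from one statement.

A *chart* for $G$ consists of:

- a valuation $d$ on $\mathfrak g(E)$ that has an orthogonal basis and rational values, extended to all valued extensions of $E$;
- an open analytic subgroup $G_+\subset G^{\rm an}$;
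- an analytic isomorphism $\log:G_+\to\{d>0\}$ over $E$, with $\log 1=0$ and derivative the identity.

We write $\exp$ for the inverse of $\log$, and $d(g)$ for $d(\log g)$. These maps need not be the usual logarithm and exponential. The group law preserves the open polydisc, so its coefficients are integral. Therefore
$$d(\log gh-\log g-\log h)\ge d(g)+d(h).\tag{3.1}$$

Let $\mathsf G\supset\mathsf B\supset\mathsf T$ be the split form of $G$ over $\mathbb Z$, so that $\mathbb X=X_*(\mathsf T)$. A *frame* consists of a finite Galois extension $L/\breve E$, an isomorphism $G_L\cong\mathsf G_L$, and an element $\mathbf x\in\mathbb X\otimes\mathbb Q$.

Conjugating $\mathsf G$ by $\mathbf x(\varpi)\in\mathsf T(C)$ gives a reductive $O_C$-model of $G$. Let $d'$ be the valuation on $\mathfrak g$ whose unit ball is the Lie algebra of this model, and let $G'_t$ be its affinoid congruence subgroup of level $t>0$. Both are defined over $L$.

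**Theorem 3.1.** *Fix a chart, a frame, $X\in\mathfrak g^*(E)$, and rational numbers $c>0$ and $r>6c$. Assume:*

1. *$I^c$ acts trivially on $L$, and $G'_c\subset G_+$;*
2. *$v(X(Y))\ge d(Y)-r-c$ and $v(X(Y))\ge d'(Y)-r$ for all $Y\in\mathfrak g(C)$.*

*Let $\bar X\in(\operatorname{Lie}\mathsf G_k)^*$ be the reduction of $\varpi^rX\circ\operatorname{Ad}\mathbf x(\varpi)$, and let $\bar\theta:\mathbb X\to k$ be a system of eigenvalues of $\bar X$. Put*
$$K=\{g\in G_+(E):d(g)>r-c\},\qquad\chi(g)=\psi_E(X(\log g)).$$
*If $\pi|_K$ contains $\chi$, then $\varphi_\pi$ is trivial on $I^{r+}$. After conjugation, $\varphi_\pi(I^r)\subset\hat T[p]$ and $\mathrm{rsw}(\nu\circ\varphi_\pi)=\varpi^{-r}\bar\theta(\nu)$ for all $\nu\in\mathbb X$.*

The function $\chi$ is a character by (3.1), since $2(r-c)-r-c>0$. We keep these data until the end of §7.

## 4. Gluing on the Fargues–Fontaine curve

Let $S$ be a test object. At a rank one point of $\operatorname{Spa}A_S\setminus\{\varpi[y]=0\}$, normalize $v(\varpi)=1$ and put $\kappa=v([y])$. For a function on an affinoid, $v$ denotes the minimum over rank one points. We write $O(>\delta)$ for a term of valuation greater than $\delta$.

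Put
$$u=\frac{\varpi-[y]}{[y^{1+r}]},\qquad w=[y^{r/2}]u .$$
Fix a rational number $\kappa_0\in(1,q)$, and define
$$\mathcal A=\{\kappa_0/q\le\kappa\le\kappa_0\},\qquad Z=\{\kappa=\kappa_0\},\qquad Z'=\{\kappa=\kappa_0/q\},$$
$$D=\{|w|\le1\},\qquad\Omega=\mathcal A\cap\{|w|\ge1\},\qquad\partial=D\cap\Omega .$$
Then $\kappa=1$ on $D$, and both $Z$ and $Z'$ lie in $\Omega$.

Frobenius is an isometry $\phi:\mathcal O(Z)\to\mathcal O(Z')$, and the curve $\mathcal X_S$ is obtained from $\mathcal A$ by gluing along $\phi$. Call a function $f$ *periodic* if $\phi(f|_Z)=f|_{Z'}$. The periodic functions on $\mathcal A$ form $\underline E(S)$ [FS, II.1–II.2].

**Lemma 4.1.** *Consider $\partial$ with the coordinate $w_0=w$, or $Z'$ with the coordinate $w_0=\varpi/[y^{q/\kappa_0}]$. If $t\in\mathbb Q$ and $v(z)>t\kappa$, then $z$ is a finite sum of monomials $[y^tb]w_0^j$ with $b\in R^+$, plus a term of valuation at least $(t+1)\kappa$.*

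*Proof.* The closure $\mathcal C$ of $A_S[w_0^{\pm1}]$ is a ring of definition, and $\varpi\in[y]\mathcal C$. So every element of $\mathcal C$ is congruent modulo $[y]\mathcal C$ to a finite sum $\sum[b_j]w_0^j$. It suffices to show that $z\in[y^t]\mathcal C$.

Let $t_0$ be the supremum of the $t'$ with $z\in[y^{t'}]\mathcal C$. We may assume it is finite. Choose rationals $t_1<t_0<t_2<t_1+1$, and write $z/[y^{t_1}]\equiv\sum[b_j]w_0^j$. Some $b_j$ is not in $y^{t_2-t_1}R^+$. Hence $\max|b_j|\ge|y|^{t_2-t_1}$ at some rank one geometric point of $S$.

Above that point, evaluate at $w_0=[b']$, where $b'$ is a unit with general residue. This gives $v(z)\le t_2\kappa$. Letting $t_2\to t_0$, we get $t<t_0$. ∎

**Lemma 4.2.** *Let $\delta\in\mathbb R$.*

*(a) If $z\in\mathcal O(Z')$ and $v(z)>\delta$, then $z=h|_{Z'}-\phi(h|_Z)$ for some $h\in\mathcal O(\mathcal A)$ with $v(h)>\delta$.*

*(b) If $z\in\mathcal O(\partial)$ and $v(z)>\delta$, then $z=f-h$, where $f\in\mathcal O(\Omega)$ is periodic, $h\in\mathcal O(D)$, and*
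$$v(f)>\delta,\qquad v(h)>\delta,\qquad v(f|_Z)>\delta+r/2 .$$

*Proof.* Choose a rational $\delta'$ with $\delta<\delta'<v(z)$. By Lemma 4.1 and successive approximation, it is enough to treat the monomials given by that lemma for $t\kappa=\delta'$, up to an error whose valuation exceeds $\delta'$ by a fixed amount.

(a) Such a monomial is $[b]\varpi^j$ with $b\in y^sR^+$ and $s=(\delta'-j)q/\kappa_0$. Solve $\beta-\beta^q=b$. If $s>0$, take $\beta=\sum_{i\ge0}b^{q^i}\in y^sR^+$. If $s\le0$, take any root. One exists because $S$ is a test object, and it lies in $y^{s/q}R^+$.

In both cases $h=[\beta]\varpi^j$ has valuation at least $\delta'$ on $\mathcal A$. Moreover $[\beta]-[\beta^q]-[b]\in\varpi[y^s]A_S$, so the error has valuation at least $\delta'+1$.

(b) Consider $z=[y^{\delta'}b]w^j$. If $j\ge0$, take $h=-z$. If $j<0$, put
$$\rho=\delta'+r/2,\qquad i=\lceil\rho\rceil,\qquad f=z\cdot(\varpi/[y])^i .$$
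Since $\varpi/[y]=1+[y^{r/2}]w$, the error on $\partial$ has valuation at least $\rho$. At a point of $\Omega$ we have
$$v(f)\ge\begin{cases}\rho+(i-\rho)(1-\kappa)&\text{if }\kappa<1,\\ \delta'&\text{if }\kappa=1,\\ \rho+(\rho+1-i)(\kappa-1)&\text{if }\kappa>1.\end{cases}$$

Summing, we get $z=f-h$ with $v(f),v(h)\ge\delta'$, and with $v(f)\ge\rho$ on $Z$ and $Z'$. By (a), we can make $f$ periodic by subtracting a function on $\mathcal A$ of valuation greater than $\delta+r/2$. Subtract the same function from $h$. ∎

**Lemma 4.3.** *Let $\zeta\in R^+$ and $b=\zeta-\zeta^q$. Suppose that $f\in\mathcal O(\Omega)$ is periodic, $h\in\mathcal O(D)$, and*
$$f-h=[y^{-r/2}b]/w+O(>-r/2)\quad\text{on }\partial .$$
*Then $f|_Z=e+[\zeta]+O(>0)$ for some $e\in\underline E(S)$.*

*Proof.* The main term is $f_1=[yb]/(\varpi-[y])$. It is $O(>0)$ on $Z$, and $-[b]+O(>0)$ on $Z'$. So $f_1+[\zeta]$ is periodic up to $O(>0)$, and Lemma 4.2(a) corrects it to a periodic function $f_2$ with $f_2|_Z=[\zeta]+O(>0)$.

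Lemma 4.2(b), applied to the error term, gives a periodic $f_3$ with $f_3|_Z=O(>0)$. The periodic function $f-f_2-f_3$ extends across $D$, so it lies in $\underline E(S)$. ∎

Now let $a_1,\dots,a_n\in R^+$. Regarding $u$ as a variable, let
$$g\in\mathsf G\big(\mathbb P^1_{A_S}\setminus\{u=[a_1],\dots,[a_n]\}\big),\qquad g=1+\frac{\operatorname{res}g}{u}+\cdots\ \text{ at }\infty .$$
Here $\operatorname{res}g\in\operatorname{Lie}\mathsf G(A_S)$.

By (2.2), applied with $r/2$, the frame identifies $G$ with $\mathsf G$ over $D$. So $g^{\mathbf x}=[\mathbf x(y)]\,g\,[\mathbf x(y)]^{-1}$ is a meromorphic section of $G$ on $D$, with poles along the legs $\xi_{a_i}=0$.

Let $\mathcal E$ be the corresponding modification of the trivial $G$-bundle on $\mathcal X_S$. Its sections are the meromorphic sections $\tau$ of $G$ that are regular away from the legs and for which $(g^{\mathbf x})^{-1}\tau$ is regular along the legs.

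**Proposition 4.4.** *The global sections $\tau$ of $\mathcal E$ with $\tau|_Z\in G_+$ and $d(\tau|_Z)>r-c$ form a nonempty $\underline K(S)$-torsor. Let $\zeta\in R^+$ satisfy $\zeta-\zeta^q=\bar X(\operatorname{res}g)$ in $\bar R$. Then each such $\tau$ satisfies*
$$X(\log\tau)|_Z=e+[\zeta]+O(>0),\qquad e\in\underline E(S).$$
*Replacing $\tau$ by $\tau g_1$, with $g_1\in\underline K(S)$, adds $X(\log g_1)$ to $e$ modulo $\varpi O_E$.*

*Proof.* On $\partial$ we have $v(1/u)=r/2$, so $g^{\mathbf x}\in G'_{r/2}$. Apply the Schwarz lemma to $\log:G'_c\to\{d>0\}$, in integral coordinates at the identity. It gives $d(g^{\mathbf x})>r/2-c$, and
$$\log g^{\mathbf x}=\operatorname{Ad}([\mathbf x(y)])(\operatorname{res}g)/u+Y_1+Y_2,\qquad d'(Y_1)\ge r,\quad d(Y_2)>r-2c .$$
Put $b=\zeta-\zeta^q$. Using hypothesis 2, (2.2) and $3c<r/2$, we obtain
$$X(\log g^{\mathbf x})=[y^{-r/2}b]/w+O(>-r/2)\quad\text{on }\partial.\tag{4.1}$$

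Put $\gamma_0=g^{\mathbf x}|_\partial$. Apply Lemma 4.2(b) in an orthogonal basis to write $\log\gamma_i=f_i-h_i$, and put
$$\gamma_{i+1}=\exp(f_i)^{-1}\gamma_i\exp(h_i).$$
By (3.1), $d(\gamma_i)>2^i(r/2-c)$. Hence the products $\tau=\exp(f_0)\exp(f_1)\cdots$ on $\Omega$ and $h=\exp(h_0)\exp(h_1)\cdots$ on $D$ converge, and $\tau=g^{\mathbf x}h$ on $\partial$.

Since $\exp$ is defined over $E$, the section $\tau$ is periodic. So it is a global section of $\mathcal E$, and
$$d(\tau|_\Omega)>r/2-c,\qquad d(h)>r/2-c,\qquad d(\tau|_Z)>r-c .$$
All global sections form a $\underline{G(E)}(S)$-torsor, and the first assertion follows.

By (3.1), on $\partial$ we have
$$X(\log\tau)=X(\log g^{\mathbf x})+X(\log h)+O(>-3c).$$
Now (4.1) and Lemma 4.3 give the formula for this $\tau$. On $Z$, (3.1) gives $X(\log\tau g_1)=X(\log\tau)+X(\log g_1)+O(>r-3c)$, which proves the rest. ∎

## 5. Two towers of flag bundles

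### 5.1. Construction

Let $A$ be a $W(k)$-algebra and $f\in A$ a nonzerodivisor, with $f$-adic completion $\hat A$. The standard parahoric group schemes over $W(k)[[t]]$ [PZ, §4] give, via $t\mapsto f$, subgroups of $\mathsf G(\hat A[1/f])$. We use $L^+\mathsf G$, the Iwahori subgroup $\mathsf I$, and the minimal parahorics $\mathsf P_s$.

Let $\mu\in\mathbb X$ be dominant, and put $m=\langle2\rho,\mu\rangle$, where $2\rho$ is the sum of the positive roots. Choose a reduced word $s_1\cdots s_m\omega$ for the open Iwahori orbit in the Schubert variety $\mathrm{Gr}_{\le\mu}$, with $\omega$ of length zero. Multiplication, followed by right multiplication by $\omega$, gives an $L^+\mathsf G$-equivariant surjection
$$\mathrm{Dem}_\mu=L^+\mathsf G\times^{\mathsf I}\mathsf P_{s_1}\times^{\mathsf I}\cdots\times^{\mathsf I}\mathsf P_{s_m}/\mathsf I\longrightarrow\mathrm{Gr}_{\le\mu}.$$

Fix dominant $\mu_1,\dots,\mu_n$. Given nonzerodivisors $f_1,\dots,f_n\in A$, let $\mathrm{Ch}(A)$ be the set of chains of $\mathsf G$-torsors $\mathcal E_0,\dots,\mathcal E_n$ on $\operatorname{Spec}A$ of the following kind. The torsor $\mathcal E_0$ is the trivial one. The torsor $\mathcal E_i$ is obtained from $\mathcal E_{i-1}$ by Beauville–Laszlo modification along $f_i$, using a chosen section of the $\mathcal E_{i-1}$-twist of $\mathrm{Dem}_{\mu_i}$.

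A chain is thus built in steps. Each step chooses a section of a bundle over some $A/f_i$, with fibre $\mathsf G/\mathsf B$ or $\mathbb P^1$. The steps commute with ring maps that keep the $f_i$ nonzerodivisors. We use two instances.

- Polynomial rings in $u$, with $f_i=u-a_i$, give a smooth projective scheme $M\to\mathbb A^n$ over $W(k)$. Let $N$ be its relative dimension. Except when lifting points, we regard $M$ as a variety over $k$.
- The rings $A_S[1/[y]]$, with the $f_i$ cutting out untilts, give the convolution of the Demazure resolutions for $B_{\rm dR}^+$-Grassmannians [FS, VI.5]. It is proper and cohomologically smooth over $(\operatorname{Spd}\breve E)^n$. Its pullback along the leg maps is a spatial diamond $\mathcal M\to\mathbb B^n$.

Both map to their Beilinson–Drinfeld Grassmannians by a map $\mathrm m$ that remembers only $\mathcal E_n$. Let $Q\subset M_0$ and $\mathcal Q\subset\mathcal M_0$ be the fibres of $\mathrm m$ over the trivial modification, at $a=0$.

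To compare the two, take $f_i=u-[a_i]$ in each of the rings
$$A_1=A_S[u],\qquad A_2=A_1/(\varpi-[y]-[y^{1+r}]u),\qquad A_3=A_2[1/[y]]=A_S[1/[y]],\qquad A_4=\bar R[u].$$
There are maps $A_1\to A_2\to A_3$ and $A_2\to A_4$. The quotients by $f_i$ are $A_S$, $R_i^{\sharp+}$, $R_i^\sharp$ and $\bar R$. The $f_i$ are nonzerodivisors in $A_2$, because $\xi_{a_i}$ is one in $A_S$.

A flag bundle over $R^{\sharp+}$ has the same sections over $R^{\sharp+}$ as over $R^\sharp$, by properness and the splitting of covers. Sections lift along $A_S\to R^{\sharp+}$ by smoothness. Step by step, it follows that $\mathrm{Ch}(A_2)\to\mathrm{Ch}(A_3)$ is bijective and that $\mathrm{Ch}(A_1)\to\mathrm{Ch}(A_2)$ is surjective.

Identify $\mathrm{Ch}(A_2)$ with $\mathcal M(S)$ by this bijection followed by left translation by $[\mathbf x(y)]$. Then $\mathrm{Ch}(A_2)\to\mathrm{Ch}(A_4)$ is a reduction map from $\mathcal M$ to $M$, lying over that of $\mathbb B^n$.

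The rings $A_2/f_i$ have no $[y]$-torsion, so
$$A_2=A_2[1/f_1\cdots f_n]\cap A_3.\tag{5.1}$$
In particular, $\mathcal Q$ reduces into $Q$.

### 5.2. Cohomology

Let $O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\sqrt q$ and the values of $\psi$ and $\chi$. Let $\Lambda$ be a finite quotient of $O$. Coefficients in $O$ are understood as compatible systems, and we trivialize Tate twists.

**Lemma 5.1.** *Let $a$ be a rank one geometric point of $\mathbb B^n$, with reduction $\bar a$. For every étale $U\to M_{\bar a}$, with tube $U^{\rm an}\to\mathcal M_a$, the map $H^*(U,\Lambda)\to H^*(U^{\rm an},\Lambda)$ is an isomorphism.*

*Proof.* We show that $R\mathrm{sp}_*\Lambda=\Lambda$, by induction along the tower. Let $M'\to M''$ be one step, and let $z'\mapsto z''$ be geometric points. Let $\mathcal U'\to\mathcal U''$ be the tubes of the strict henselizations at these points, defined as inverse limits. The stalks in question are $R\Gamma(\mathcal U',\Lambda)$ and $R\Gamma(\mathcal U'',\Lambda)$. So it suffices to show that the geometric fibres of $\mathcal U'\to\mathcal U''$ are acyclic.

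For constant coefficients, a fibre over $\operatorname{Spa}(C',C'^+)$ has the same cohomology as the fibre over $\operatorname{Spa}(C',O_{C'})$. Let $k'$ be the residue field of $O_{C'}$. Over this point, the analytic step is the generic fibre of a flag variety over $O_{C'^\sharp}$, with its usual reduction map. The fibre of $\mathcal U'$ is the tube in it of
$$M'_{(z')}\times_{M''_{(z'')}}\operatorname{Spec}k'.$$
Nearby cycles of a smooth formal scheme are trivial ([Be, §5], [Hu, §3.5]), so the tube has the cohomology of this scheme. That cohomology is $\Lambda$, by local acyclicity of the smooth map $M'\to M''$. ∎

The cohomology sheaves of $M\to\mathbb A^n$ are constant, since they are extensions of constant sheaves and $\mathbb A^n$ is acyclic. By Lemma 5.1, $\mathrm{sp}^*$ identifies them with those of $\mathcal M\to\mathbb B^n$. We use this to transport the trace $\int:H^{2N}\to\Lambda$ to the fibres of $\mathcal M$. The transported trace trivializes the dualizing complex of a fibre, since that complex is invertible and the fibre is connected.

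### 5.3. The big cell

Extend $\mathcal E_n$ from the $u$-line to $\mathbb P^1$, using its trivialization near $\infty$. Let $j:M^\circ\hookrightarrow M$ be the open locus where the resulting bundle is trivial. On $M^\circ$, the torsor $\mathcal E_n$ is represented by a unique $g$ that is regular away from the legs and has $g(\infty)=1$. This gives a $\mathsf G$-equivariant map $\operatorname{res}:M^\circ\to\operatorname{Lie}\mathsf G$, which vanishes on $Q$.

Let $\mathcal L$ be the Artin–Schreier sheaf on $M^\circ$ attached to $\psi$ and $\pm\bar X\circ\operatorname{res}$. It is canonically trivial on $Q$, and hence on an étale neighbourhood of $Q$. Excision gives maps
$$H^*_Q(M_0,\Lambda)\to H^*(M_0,j_!\mathcal L^{\pm1}).\tag{5.2}$$

Modifying the trivial bundle on the Fargues–Fontaine curve gives a map $\mathcal M\to\mathrm{Bun}_G$.

**Proposition 5.2.** *The tube of $M^\circ$ maps into the locus of trivial bundles. The resulting $G(E)$-torsor reduces to $K$, and the local system attached to $\chi$ is $\mathrm{sp}^*\mathcal L$. This identification respects the tautological trivializations on $\mathcal Q$.*

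*Proof.* An $S$-point of the tube lifts to $\mathrm{Ch}(A_1)\subset M(A_S)$. The lift lies in $M^\circ(A_S)$, because the kernel of $A_S\to\bar R$ lies in the Jacobson radical. So Proposition 4.4 applies.

The $K$-torsor defined there depends only on the modification, not on the lift. The map $\tau\mapsto(e,\zeta)$ identifies its pushout along $X\circ\log:K\to E/\varpi O_E$ with the pushout of the $\mathbb F_q$-torsor $\zeta-\zeta^q=\bar X(\operatorname{res}g)$. Now apply $\psi_E$. On $\mathcal Q$, the section $\tau=1$ corresponds to $(0,0)$. ∎

## 6. A computation over the residue field

Let $\mathbb G_m$ act on $M$ through the sum of the positive coroots. At each step of the tower the tangent weights of $\mathsf T$ are roots. So the fixed locus is a finite disjoint union of sections $z:\mathbb A^n\to M$.

Each $z$ has a *type* $\nu(z)=(\nu_1,\dots,\nu_n)\in\mathbb X^n$, meaning that $\mathrm m(z)=\prod(u-a_i)^{\nu_i}$. Call $\nu$ *balanced* if $\sum\nu_i=0$. A section of balanced type lies in $M^\circ$, and $\operatorname{res}=-\sum a_i\nu_i$ on it. The other sections are disjoint from $M^\circ$.

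Let $\mathbf a\in H^{d_0}_Q(M_0,O)$ and $\mathbf b\in H_Q^{2N-d_0}(M_0,O)$ be classes with $\mathbb G_m$-equivariant lifts $\tilde{\mathbf a}$ and $\tilde{\mathbf b}$, supported on $Q$. Write $H^*_{\mathbb G_m}(\mathrm{pt})=O[\hbar]$. The Euler class of the normal bundle of $z$ is $e_z\hbar^N$, with $e_z$ a nonzero integer. Put
$$c_\nu=\sum_{\nu(z)=\nu}\frac{\tilde{\mathbf a}|_z\,\tilde{\mathbf b}|_z}{e_z\hbar^N}\in O[1/\ell],\qquad\Delta=\prod_ze_z .$$
Note that $c_\nu=0$ unless $\nu$ is balanced.

**Proposition 6.1.** *For each $\Lambda$, there are a connected étale neighbourhood $(U,o)$ of $0\in\mathbb A^n$ and classes*
$$\mathbf A\in H^{d_0}(M_U,j_!\mathcal L),\qquad\mathbf B\in H^{2N-d_0}(M_U,j_!\mathcal L^{-1})$$
*with the following properties. At $o$ they are the images of $\mathbf a$ and $\mathbf b$ under (5.2). For $s,s'\in U(k)$ over the same point of $\mathbb A^n$,*
$$\Delta\int\mathbf A_s\cup\mathbf B_{s'}=\sum_\nu(\Delta c_\nu)\,\psi\big(\pm(t_\nu(s)-t_\nu(s'))\big)\quad\text{in }\Lambda.$$
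*Here $t_\nu\in\mathcal O(U)$ satisfies $t_\nu^p-t_\nu=\sum_ia_i\bar\theta(\nu_i)$ and $t_\nu(o)=0$.*

*Proof.* The connected group $\mathsf G$ acts trivially on $H^*_Q(M_0)$. So we may conjugate $\bar X$, and assume that it kills the positive root spaces and equals $\bar\theta$ on $\operatorname{Lie}\mathsf T$.

Its $\mathbb G_m$-orbit then extends to a family $\bar X_t$, for $t\in\mathbb A^1$, with $\bar X_1=\bar X$ and $\bar X_0=\bar\theta$. The corresponding Artin–Schreier sheaves form a $\mathbb G_m$-equivariant sheaf $\mathcal L_\bullet$ on $M^\circ\times\mathbb A^1$, which is trivial on $Q\times\mathbb A^1$.

The action contracts $\mathbb A^1$ to $0$. By the contraction lemma and proper base change,
$$H^*_{\mathbb G_m}(M_U\times\mathbb A^1,j_!\mathcal L_\bullet)=H^*_{\mathbb G_m}(M_U,j_!\mathcal L_0).\tag{6.1}$$
The colimit of the right side over $U$ is $H^*_{\mathbb G_m}(M_0,j_!\mathcal L_0)$. So for small $U$, the class $\tilde{\mathbf a}$ extends to a class $\tilde{\mathbf A}$ in (6.1).

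The restriction of $\tilde{\mathbf A}$ to $M_0\times\mathbb A^1$ is the class defined by $\tilde{\mathbf a}$. Indeed, the two agree at $t=0$, and the contraction lemma applies again. Construct $\tilde{\mathbf B}$ in the same way. Let $\mathbf A$ and $\mathbf B$ be the restrictions to $t=1$, and shrink $U$ so that the $t_\nu$ exist.

The number $\int\tilde{\mathbf A}_{s,t}\cup\tilde{\mathbf B}_{s',t}$ is a section of a constant sheaf on the $t$-line, so we may compute it at $t=0$. There the cup product is an equivariant class with constant coefficients. The equivariant cohomology of a fibre of $M$ is free over $O$. Hence the Atiyah–Bott localization formula, multiplied by $\Delta$, holds over $\Lambda$.

Unbalanced sections contribute zero, since they avoid $M^\circ$. On a balanced section $z$ of type $\nu$, the function $t_\nu$ trivializes $\mathcal L_0$. Since $U$ is connected, the value of $\tilde{\mathbf A}$ at $z(s)$ is $\tilde{\mathbf a}|_z$ in this trivialization. The same holds for $\tilde{\mathbf B}$ and $\tilde{\mathbf b}$. The trivializations at $s$ and $s'$ differ by $\psi(\pm(t_\nu(s)-t_\nu(s')))$, and the formula follows. ∎

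## 7. Proof of Theorem 3.1

### 7.1. Input from Fargues–Scholze

Put $\mathfrak S=\operatorname{Spd}C/I^r$. Over $\mathfrak S$, the frame identifies the local Hecke stack of $G$ with that of $\mathsf G$. By Lemma 2.2, the leg map lifts to $\mathfrak S$, with $0$ going to the tautological point. We use the following facts.

**(a) Geometric Satake** [FS, Chapter VI]. Let $V=V_{\mu_1}\boxtimes\cdots\boxtimes V_{\mu_n}$ be a product of Weyl modules over $O$. Its Satake sheaf $\mathcal S_V$ on $\mathrm{Gr}\to\mathfrak S^n$ is the convolution of the sheaves $\mathcal S_{\mu_i}$, and its relative cohomology is the constant sheaf $V$.

Where the legs are distinct, its cohomology on a closed union $\bigcup_{\nu\in\Sigma}S_\nu$ of semi-infinite orbits is the quotient $\bigoplus_{\nu\in\Sigma}V(\nu)$ of $V$.

Let $\alpha\in V$ and $\beta\in V^*$ be invariant under the diagonal $\hat G$. Over the diagonal they give maps $\delta\to\mathcal S_V\to\delta$, where $\delta$ is the unit sheaf.

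**(b) Hecke operators** [FS, IX.2]. Regard a smooth $\Lambda$-representation $\mathcal P$ of $G(E)$ as a sheaf on $\mathrm{Bun}_G$, by extension by zero. Let $\mathcal W$ be its pullback to $\mathrm{Gr}$. The stalk of $T_V\mathcal P$ at the trivial bundle is the relative cohomology of $\mathcal W\otimes\mathcal S_V$.

This complex on $\mathfrak S^n$ becomes constant on $(\operatorname{Spd}C)^n$. Its cohomology sheaves therefore come from smooth representations of $(I^r)^n$.

The same holds with $\mathcal S_V$ replaced by any convolution of one-leg kernels, such as $\mathrm m_*\Lambda$. To see this, apply the equivalence $D_{\text{ét}}(\mathrm{Bun}_G)\simeq D_{\text{ét}}(\mathrm{Bun}_G\times\operatorname{Spd}C)$ of [FS, Corollary V.2.3] one leg at a time.

**(c) Excursion operators** [FS, IX.4–IX.5]. For $\gamma\in(I^r)^n$, the excursion operator $\mathsf S_\gamma$ is the composite
$$\mathcal P\xrightarrow{\alpha}H^0(\mathrm{Gr}_0,\mathcal W\otimes\mathcal S_V)\xrightarrow{\gamma}H^0(\mathrm{Gr}_0,\mathcal W\otimes\mathcal S_V)\xrightarrow{\beta}\mathcal P .$$
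It comes from an element of the Bernstein centre over $O$, compatibly with change of coefficients. It acts on $\pi$ by $f(\varphi_\pi(\gamma_1),\dots,\varphi_\pi(\gamma_n))$, where $f(g)=\beta(g\alpha)$.

### 7.2. Passing to the tower

For one leg, with $m=\langle2\rho,\mu\rangle$, there are equivariant maps $\mathcal S_\mu\to\mathrm m_*O[m]\to\mathcal S_\mu$ whose composite is a nonzero scalar.

Over $\operatorname{Spd}C$, this follows by specialization to the Witt vector affine Grassmannian, which is an equivalence on universally locally acyclic sheaves [FS, Corollary VI.6.7]. There the equivariant decomposition theorem shows that $\mathrm m_*O[1/\ell]$ is a sum of shifted Satake sheaves. One summand is $\mathcal S_\mu[-m]$, since $\mathrm{Dem}_\mu$ surjects onto $\mathrm{Gr}_{\le\mu}$.

The scalar can be read off on $H^{-m}(\mathrm{Gr},-)$. For both sheaves this module has rank one, with trivial action of $I^r$. So averaging the two maps over the pro-$p$ group $I^r$ does not change the scalar, and the averaged maps descend to $\mathfrak S$.

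Convolving, we obtain maps over $\mathfrak S^n$,
$$\mathcal S_V\xrightarrow{\ \iota\ }\mathrm m_*O[d_0]\xrightarrow{\ \iota'\ }\mathcal S_V,\qquad\iota'\iota=\lambda\in O\setminus\{0\},\qquad d_0=\sum_i\langle2\rho,\mu_i\rangle .$$

The map $\iota\alpha$ is a class in $H^{d_0}_{\mathcal Q}(\mathcal M_0,O)$. By Poincaré duality, $\beta\iota'$ is given by cup product with a class in $H^{2N-d_0}_{\mathcal Q}(\mathcal M_0,O)$, followed by $\int$. Since $\mathcal Q$ reduces into $Q$, Lemma 5.1 gives a map
$$H^*_{\mathcal Q}(\mathcal M_0)\to H^*\big(\mathcal M_0,(M_0\setminus Q)^{\rm an}\big)\cong H^*_Q(M_0).$$
Let $\mathbf a$ and $\mathbf b$ be the images of the two classes.

The groups $H^*_Q(M_0,O[1/\ell])$ vanish in odd degrees. This follows from the decomposition theorem, the parity vanishing of intersection complexes on the affine Grassmannian, and the evenness of $H^*(M_0)$. So after rescaling $\iota$ and $\iota'$, the classes $\mathbf a$ and $\mathbf b$ have equivariant lifts, and §6 applies.

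Write $\alpha=\sum\alpha_\nu$ for the decomposition into $\hat T^n$-weights. Only balanced $\nu$ occur.

**Lemma 7.1.** *We have $c_\nu=\lambda\,\beta(\alpha_\nu)$.*

*Proof.* Invert $\ell$. Choose $a\in k^n\subset\mathbb B^n(F)$ with distinct coordinates, and identify the cohomology of $M_0$, $M_a$, $\mathcal M_a$ and $\mathcal M_0$. Give $\mathbb X^n$ the product of the dominance orders. For a lower set $\Sigma$, let $M(\Sigma)\subset M_a$ and $\mathcal M(\Sigma)\subset\mathcal M_a$ be the preimages of $\bigcup_{\nu\in\Sigma}S_\nu$. Let $J(\Sigma)$ and $J^{\rm an}(\Sigma)$ be the kernels of restriction to these closed subsets.

*Step 1: $J(\Sigma)=J^{\rm an}(\Sigma)$.* In a given component of the Grassmannian, lying in $\bigcup_{\nu'\le\nu}S_{\nu'}$ is a Plücker condition. It says that for each dominant character $\eta$, the highest weight vector of the Weyl module of $\mathsf G$, multiplied by $\prod f_i^{\langle\eta,\nu_i\rangle}$, is a regular section of the bundle associated with $\mathcal E_n$.

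By (5.1), this condition passes from $A_3$ to $A_2$, and hence to $A_4$. So $\mathcal M(\Sigma)$ reduces into $M(\Sigma)$, and $J(\Sigma)\subset J^{\rm an}(\Sigma)$.

The set $M(\Sigma)$ is a union of attracting cells. Hence $\dim J(\Sigma)=\sum_{\nu\notin\Sigma}n_\nu$, where $n_\nu$ is the number of fixed points of type $\nu$. By (a), and the decomposition of $\mathrm m_*O[1/\ell]$ into Satake sheaves, $\dim J^{\rm an}(\Sigma)=\sum_{\nu\notin\Sigma}n'_\nu$. Here the $n'_\nu$ are the weight multiplicities of a representation of $\hat G^n$.

Both functions are $W^n$-invariant; for $n_\nu$ this holds because $\mathsf G^n$ acts on $M_a$. They have the same total sum. The sum of $n'_\nu-n_\nu$ over any upper set is nonnegative. Applying the longest element of $W^n$, the same is true over any lower set. Since the total is zero, all these sums vanish. This proves Step 1.

*Step 2.* Let $\sigma_z$ be the class of the closure of the repelling cell of $z$. These classes form a basis, both equivariantly and not. The class $\sigma_z$ is supported over the opposite semi-infinite orbits of types $\ge\nu(z)$. Hence $J(\Sigma)$ is spanned by the $\sigma_z$ with $\nu(z)\notin\Sigma$. Taking $\Sigma=\{\nu':\nu'\not\ge\nu\}$, Step 1 and (a) give
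$$\iota(V(\nu))\subset\operatorname{span}\{\sigma_z:\nu(z)\ge\nu\}.\tag{7.1}$$

*Step 3.* Expand $\tilde{\mathbf a}=\sum_\nu\tilde{\mathbf a}(\nu)$ in this basis, grouping terms by type. The matrix $(\sigma_z|_{z'})$ is block triangular and nonsingular, and $\tilde{\mathbf a}$ vanishes at unbalanced fixed points. So every minimal $\nu$ with $\tilde{\mathbf a}(\nu)\ne0$ is balanced.

Distinct balanced types are incomparable. Hence, for balanced $\nu$, the classes $\tilde{\mathbf a}$ and $\tilde{\mathbf a}(\nu)$ agree at the fixed points of type $\nu$. The class $\tilde{\mathbf b}$ also vanishes at unbalanced fixed points. So localization gives, for balanced $\nu$,
$$c_\nu=\int\mathbf a(\nu)\cup\mathbf b,\qquad\int\sigma_z\cup\mathbf b=0\quad\text{if }\nu(z)>\nu .$$

Finally, $\mathbf a=\sum\iota(\alpha_\nu)$ in $H^*(M_a)$. By (7.1), $\iota(\alpha_\nu)-\mathbf a(\nu)$ is a combination of the $\sigma_z$ with $\nu(z)>\nu$. Therefore
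$$c_\nu=\int\iota(\alpha_\nu)\cup\mathbf b=\beta(\iota'\iota\alpha_\nu)=\lambda\,\beta(\alpha_\nu).\qquad∎$$

### 7.3. The excursion operators

Let $\Pi=\operatorname{Hom}(k,\mathbb F_p)$. This is the Galois group of the compositum of the coverings $t^p-t=ba$ of $\mathbb A^1_k$, for $b\in k$. By §2.2, there is a surjection $\Pi\to I^r/I^{r+}$ dual to $\pm\varpi^r\mathrm{rsw}$. Define $\varphi_\theta:\Pi\to\hat T[p]$ by
$$\nu(\varphi_\theta(\gamma'))=\psi\big(\pm\gamma'(\bar\theta(\nu))\big).$$

Let $\mathcal P_O=\text{c-Ind}_K^{G(E)}\chi$, with canonical generator $\mathbf v$. Let $\gamma\in(I^r)^n$ and $\gamma'\in\Pi^n$ have the same image in $(I^r/I^{r+})^n$. We claim that
$$\mathsf S_\gamma\mathbf v=f(\varphi_\theta(\gamma'))\,\mathbf v .\tag{7.2}$$

Let $\mathbf v^\vee:\mathcal P_O\to\chi$ be any $K$-equivariant functional, and take $\mathcal P=\mathcal P_O\otimes\Lambda$. Put $H=H^{d_0}(\mathcal M_0,\mathcal W)$. By (b), the corresponding relative cohomology sheaf $\mathcal H$ on $\mathbb B^n$ comes from a smooth action of $(I^r)^n$ on $H$.

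Let $h=\iota\alpha(\mathbf v)\in H$, and let $h^\vee=\mathbf v^\vee\beta\iota':H\to\Lambda$. Since $\iota$ and $\iota'$ are equivariant,
$$h^\vee(\gamma h)=\lambda\,\mathbf v^\vee(\mathsf S_\gamma\mathbf v).\tag{7.3}$$

By Proposition 5.2, $\mathbf v$ and $\mathbf v^\vee$ give maps of sheaves on $\mathcal M$,
$$\mathrm{sp}^*j_!\mathcal L\to\mathcal W,\qquad\mathcal W\otimes\mathrm{sp}^*j_!\mathcal L^{-1}\to\Lambda .$$
The pairing that they induce is $\mathbf v^\vee(\mathbf v)$ times the canonical one.

Take $U$, $\mathbf A$ and $\mathbf B$ from Proposition 6.1. Then $\mathbf A$ gives a section of $\mathcal H$ over $U^{\rm an}$, and $\mathbf B$ gives a homomorphism $\mathcal H|_{U^{\rm an}}\to\Lambda$. Their values at $o$ are $h$ and $h^\vee$, by the last assertion of Proposition 5.2.

For rational $r'>r$, the polydisc $y^{r'-r}\mathbb B^n$ reduces to $0$. So it lifts to $U^{\rm an}$ through $o$. By Lemma 2.2, $h$ is then fixed by $(I^{r'})^n$. Hence $h$ generates a finite submodule $H'\subset H$ on which $(I^{r+})^n$ acts trivially.

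By Lemma 2.1, the sheaf attached to $H'$ is the pullback under $\mathrm{sp}$ of the local system on $\mathbb A^n$ given by the action of $\Pi^n$ on $H'$. Choose a finite quotient of $\Pi^n$ whose covering $\tilde{\mathbb A}\to\mathbb A^n$ trivializes $H'$ and carries all the $t_\nu$. Shrink $U$ so that it maps to $\tilde{\mathbb A}$, respecting base points.

Since $U^{\rm an}$ is connected, our section and our homomorphism are the constants $h$ and $h^\vee$ in the resulting trivialization of $H'$.

The image of $U$ is open and dense in the irreducible variety $\tilde{\mathbb A}$. So there are $s,s'\in U(k)$ whose images differ by any prescribed deck transformation. They determine two $F$-points of $U^{\rm an}$ over one point of $\mathbb B^n$. Evaluate the section at the first and the homomorphism at the second. Proposition 6.1 and Lemma 7.1 give
$$\Delta\,h^\vee(\gamma h)=\mathbf v^\vee(\mathbf v)\,\Delta\lambda\sum_\nu\beta(\alpha_\nu)\prod_i\nu_i(\varphi_\theta(\gamma'_i))=\Delta\lambda\,f(\varphi_\theta(\gamma'))\,\mathbf v^\vee(\mathbf v).$$

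Compare this with (7.3). The nonzero scalar $\Delta\lambda$ does not depend on $\Lambda$, so we may pass to $O$ and cancel it. Since $K$ is pro-$p$, the functionals $\mathbf v^\vee$ separate the $\chi$-isotypic vectors of $\mathcal P_O$. This proves (7.2).

### 7.4. Conclusion

If $\pi$ contains $\chi$, it is a quotient of a base change of $\mathcal P_O$. The functions $f=\beta(g\alpha)$ span, over $O[1/\ell]$, all functions on $\hat G^n$ that are invariant under left and right diagonal translation. Excursion operators are linear in $f$, and $\mathcal P_O$ is torsion free. So (7.2) holds for every invariant $f$ defined over $O$, and
$$f(\varphi_\pi(\gamma))=f(\varphi_\theta(\gamma')).$$

Thus $\varphi_\pi$ and $\varphi_\theta$ have the same pseudocharacter as homomorphisms from $I^r\times_{I^r/I^{r+}}\Pi$ to $\hat G$. Their images are finite $p$-groups, so both are completely reducible. They are therefore conjugate ([La, Proposition 11.7], [BHKT, Theorem 4.5]). This is Theorem 3.1. ∎

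## 8. Proofs of Theorems A, B and C

### Proof of Theorem A

Choose a smooth affine $O_E$-model $\mathcal G$ of $G$. Formal coordinates at its identity give a chart, with $d$ defined by the lattice $\operatorname{Lie}\mathcal G$. Put $K_t=\{g\in G_+(E):d(g)>t\}$. Let $n=n(\pi)$ be the least integer $n\ge0$ with $\pi^{K_n}\ne0$.

The group $G(E)$ acts cocompactly on its building. For $x$ in a compact set there is a constant $b$ with $K_{t+b}\subset G(E)_{x,t}\subset K_{t-b}$ for large $t$. So $n(\pi)-\operatorname{depth}\pi$ is bounded, and we may work with $n$.

*Upper bound.* Any frame satisfies hypothesis 1 of Theorem 3.1 for large $c$. Apply that theorem with $X=0$ and $r=n+7c$. It shows that $\varphi_\pi$ is trivial on $I^{n+7c}$.

*Lower bound.* We use a compactness argument in the style of Howe. Let $\Xi\subset\mathfrak g^*(E)$ be the lattice dual to $\operatorname{Lie}\mathcal G$. Let $X_0\in\Xi$, with a system of eigenvalues $\theta$. We attach to $X_0$ a neighbourhood of one of two kinds.

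(i) Suppose $\theta=0$. By the hypothesis on the characteristic, $X_0$ corresponds to a nilpotent element of the Lie algebra of the derived group. An $E$-rational cocharacter contracts it to $0$, by Jacobson–Morozov or [Mc, Theorem 26]. So there is $g\in G(E)$ with $gX_1\in\varpi\Xi$ for all $X_1$ near $X_0$.

(ii) Suppose $\theta\ne0$, and put $\omega=\min_\nu v(\theta(\nu))$. Identify $G_C$ with $\mathsf G_C$ so that $X_0$ kills the positive root spaces, and take $\mathbf x$ sufficiently antidominant. Then $v(X_0(Y))\ge d'(Y)+\omega$ for all $Y$, and the reduction of $\varpi^{-\omega}X_0$ has a nonzero system of eigenvalues.

A small change of the identification does not change the integral model. So we may take the identification to be defined over a finite separable extension, and we obtain a frame. All $X_1$ near $X_0$ satisfy the same inequality and have the same reduction.

Finitely many of these neighbourhoods cover $\Xi$. So only finitely many elements $g$, numbers $\omega$ and frames occur. Choose $c$ greater than all the $|\omega|$, and such that all these frames satisfy hypothesis 1.

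Now let $n=n(\pi)$ be large. By (3.1), $\log$ identifies $K_{n/2}/K_n$ with a quotient of lattices. Hence $K_{n/2}$ acts on some nonzero vector $\mathbf v$ of $\pi$ by $\psi_E\circ X\circ\log$, where $X=\varpi^{-n}X_1$ and $X_1\in\Xi$.

Suppose that $X_1$ lies in a neighbourhood of kind (i). For $h\in K_{n-1}$ we have $g^{-1}hg\in K_{n/2}$, and
$$d\big(\log(g^{-1}hg)-\operatorname{Ad}(g^{-1})\log h\big)\ge2n-O(1)>n .$$
Since $gX\in\varpi^{1-n}\Xi$, it follows that $h$ fixes $\pi(g)\mathbf v$. This contradicts the minimality of $n$.

So $X_1$ lies in a neighbourhood of kind (ii). Hypothesis 2 then holds with $r=n-\omega$. For large $n$ we have $r>6c$ and $K_{r-c}\subset K_{n/2}$. Theorem 3.1 applies with $\bar\theta\ne0$, so $\varphi_\pi$ is nontrivial on $I^{r}$. Hence $\operatorname{depth}\varphi_\pi\ge n-c$. The remaining values of $n$ are absorbed by enlarging $c$.

*Finite fibres.* By the lower bound, all members of a fibre have nonzero fixed vectors under one group $K_n$. So they lie in finitely many Bernstein components [BD].

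Fix one component, given by a Levi subgroup $G_1$ and a supercuspidal representation $\sigma$. Its cuspidal supports are the twists $\sigma_z$ by unramified characters, where $z$ runs over the torus $Z(\hat G_1)^{W_E,\circ}$. The correspondence is compatible with twisting and parabolic induction [FS, Theorem I.9.6]. So a representation with cuspidal support $\sigma_z$ has a parameter that sends a fixed Frobenius element $\mathrm{Fr}$ to $z\,\varphi_\sigma(\mathrm{Fr})$.

These two factors commute. In a faithful representation of the finite form of the $L$-group, the eigenvalues of $z$ are thus ratios of eigenvalues of $\varphi_\pi(\mathrm{Fr})$ and $\varphi_\sigma(\mathrm{Fr})$. For a given $\varphi_\pi$, this leaves finitely many $z$. Each cuspidal support belongs to finitely many irreducible representations. ∎

### Proof of Theorem B

Choose a maximal $E$-torus that splits over a tame Galois extension $E'$ and whose apartment over $E'$ contains $x$. A Chevalley system gives a frame with $L=E'\breve E$, for which $d'$ and the groups $G'_t$ are the Moy–Prasad filtrations at $x$.

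These filtrations are Galois stable. By tame descent [KP], $d'$ is the base change of its restriction $d$ to $\mathfrak g(E)$, and $G'_t\cap G(E)=G(E)_{x,t}$ for $t>0$. Let $G_+=\bigcup_{t>0}G'_t$, descended to $E$.

Root and torus coordinates give an isomorphism $\log':G_+\to\{d>0\}$ over $E'$. Choose $b\in O_{E'}$ of trace $1$, and put
$$\log=\sum_{\sigma\in\operatorname{Gal}(E'/E)}\sigma(b\log').$$
This map is defined over $E$, has integral coefficients, and has derivative the identity. So it is an isomorphism of open polydiscs, and we have a chart. It agrees with $\log'$ to first order, so it induces the Moy–Prasad isomorphism.

Choose $c<r/6$ so small that $G(E)_{x,(r-c)+}=G(E)_{x,r}$. Then the hypotheses of Theorem 3.1 hold. The Borel subgroup defining $\theta$ extends to the $O_C$-model, by properness of the flag scheme. Hence $\varpi^r\theta$ is integral, and it reduces to a system of eigenvalues of $\bar X$. Theorem 3.1 now gives Theorem B. ∎

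### Proof of Theorem C

We use a standard consequence of Kempf's theory [Ke].

**Lemma 8.1.** *Let $\vartheta$ be an automorphism, of order prime to $p$, of a reductive $k$-group $H$. Suppose that it acts compatibly on a representation of $H$, and let $Y$ be an eigenvector. If $HY$ is not closed, then some cocharacter of $H^\vartheta$ takes $Y$ to a limit in the closed orbit of $\overline{HY}$.*

*Proof.* Rescale the action so that $\vartheta$ fixes $Y$. Kempf's optimal cocharacters, for a $\vartheta$-invariant length, form a $\vartheta$-stable torsor under a unipotent group. Since $\vartheta$ has order prime to $p$, it has a fixed point. ∎

If $\pi$ has depth zero, apply Theorem B with $X=0$ and every $r>0$. Otherwise, $\pi$ contains a character as in Theorem B with $r=\operatorname{depth}\pi$. This proves the inequality, with equality exactly when $\bar\theta\ne0$.

Suppose that $\bar\theta=0$, so that $\bar X$ is unstable under $\mathsf G_k$. Let $H\subset\mathsf G_k$ be the reductive quotient at $x$ over $L$. It contains $\mathsf T$. We show that, under either hypothesis, $\bar X$ is unstable under $H$.

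If $r\in\mathbb Z_{(p)}$, enlarge the tame extension $L$ so that $r\in v(L^\times)$. Then $\bar X\in(\operatorname{Lie}H)^*$, and the closure of its $H$-orbit meets $(\operatorname{Lie}\mathsf T)^*$. A $\mathsf T$-fixed unstable vector is zero, since $\mathsf T$ lies in its optimal parabolic subgroup and so contains an optimal cocharacter. Hence $\bar X$ is $H$-unstable. This case is also in [CDT].

Now let $p$ be very good. The point $x$ defines a homomorphism from some $\mu_b$ to the adjoint torus. Its connected centralizer is $H$, and it preserves the line $k\bar X$.

The stabilizer of this nilpotent line in the adjoint group is smooth, because centralizers are smooth in very good characteristic. So it lies scheme-theoretically in the optimal parabolic subgroup $P$. Thus $P$ is a $\mu_b$-fixed point of its flag variety.

By a tangent space computation, each component of the fixed scheme is a single $H$-orbit. It is projective, so it contains a $\mathsf T$-fixed point. Hence $P$ contains an $H$-conjugate of $\mathsf T$, and this torus contains an optimal cocharacter. So $\bar X$ is $H$-unstable.

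Apply Lemma 8.1 to a generator of $\operatorname{Gal}(L/\breve E)$. It shows that $\bar X$ is unstable under the reductive quotient over $\breve E$. By [Ke, Theorem 4.2], there is a destabilizing cocharacter over $\mathbb F_q$.

Moving $x$ slightly along this cocharacter gives a point $x'$ such that $G(E)_{x',r}\subset G(E)_{x,r}$ and our character is trivial on $G(E)_{x',r}$. Then $\operatorname{depth}\pi<r$, a contradiction. ∎

## 9. Epipelagic representations and Kloosterman sheaves

Let $G$ be tame and absolutely almost simple, with root system $\Phi$. Let $x$ be a rational point of order $m$, in the sense of [RY] and [Y, §2.2]. Let $\pi$ contain the character of $G(E)_{x,1/m}$ given by a stable functional $X$. By Theorem B, all slopes of $\varphi_\pi$ are at most $1/m$, for every $p$.

**Corollary 9.1.** *Assume that $p\nmid m$ and that $p$ is not a torsion prime for $\hat G$. After conjugation, $\varphi_\pi$ maps wild inertia into $\hat T$. A generator of tame inertia acts on $\hat T$ by an elliptic element of order $m$ that permutes the roots freely. Moreover*
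$$\hat{\mathfrak g}^I=0,\qquad\operatorname{Swan}(\hat{\mathfrak g})=\frac{\#\Phi}m,\qquad\operatorname{Swan}(V)=\frac1m\sum_{\bar\theta(\nu)\ne0}\dim V(\nu)$$
*for every algebraic representation $V$ of the tame form of the $L$-group.*

*Proof.* A generator $\tau$ of tame inertia induces an automorphism $\vartheta$ of $\mathsf G_k$ of order $m$. The functional $\bar X$ is an eigenvector whose eigenvalue is a primitive $m$-th root of unity, and it is stable under $\mathsf G_k^{\vartheta,\circ}$ [RY, Theorem 4.1].

By Lemma 8.1, its $\mathsf G_k$-orbit is closed, so $\bar X$ is conjugate to $\bar\theta$. Its reduced connected stabilizer is then reductive of maximal rank, and has finitely many $\vartheta$-fixed points. So this stabilizer is a torus [St1, 10.12].

A root group $U_\alpha$ fixes $\bar\theta$ when $\bar\theta(\alpha^\vee)=0$. Hence $\bar\theta(\alpha^\vee)\ne0$ for all $\alpha$. The automorphism $w$ of the torus induced by $\vartheta$ is elliptic, and it scales $\bar\theta$ by a primitive $m$-th root of unity. So it has order $m$ and permutes the roots freely.

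By Theorem B, no root of $\hat G$ is trivial on $\varphi_\pi(I^{1/m})\subset\hat T[p]$. The centralizer of this subgroup is connected [St2, 2.28], so it is $\hat T$. In particular, $\bar\theta$ has trivial stabilizer in $W$.

It follows that inertia normalizes $\hat T$. Wild inertia centralizes $I^{1/m}/I^{(1/m)+}$, so it maps into $\hat T$.

Let $w'$ be the action of $\tau$ on $\hat T$. The element $\bar\theta\otimes\varpi^{-1/m}$ is fixed by $w'\otimes\tau$, since $\mathrm{rsw}$ is equivariant. It is fixed by $w\otimes\tau$, since $X$ is $E$-rational. As $w$ and $w'$ lie in the same coset of $W$, they are equal.

So $\operatorname{Lie}\hat T$ is tame and has no invariants, while every root space has slope $1/m$. Finally, the subgroup of index $m$ in $I$ maps into $\hat T$. By Hasse–Arf, each weight $\nu$ gives a character of that subgroup with Swan conductor $0$ or $1$. The conductor is $1$ exactly when $\bar\theta(\nu)\ne0$. ∎

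For $p\nmid|W|$, this local statement also follows from [CF], whose results on Yu's representations extend to some smaller primes.

**Corollary 9.2.** *Let $G$ be split over $\mathbb F_q(t)$, and let $\mathbf P$ be an admissible parahoric subgroup with $m=m(\mathbf P)$. Assume that $p$ is as in Corollary 9.1. Then for every stable functional $X$, Yun's local system $\mathrm{Kl}_{\hat G,\mathbf P}(1,X)$ is cohomologically rigid, and*
$$-\chi_c\big(\mathbb G_m,\mathrm{Kl}^V_{\hat G,\mathbf P}(1,X)\big)=\frac1m\sum_{\bar\theta(\nu)\ne0}\dim V(\nu).$$

*Proof.* The local system is attached to a cuspidal automorphic representation whose component $\pi_\infty$ is epipelagic [Y, §§2–3]. By Chebotarev's theorem and local-global compatibility [La, GL, LH], the semisimplified local monodromy of $\mathrm{Kl}^V$ at $\infty$ is $V\circ\varphi_{\pi_\infty}$.

So Corollary 9.1 gives the hypotheses under which rigidity is proved in [Y, §5]. The local system is tame at $0$ by [Y, §4], and the Euler characteristic follows from the Grothendieck–Ogg–Shafarevich formula. ∎
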